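\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Curves without the Lefschetz properties]
{Smooth arithmetically Cohen--Macaulay curves in $\PP^4$ without the Lefschetz properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth arithmetically Cohen--Macaulay curves in $\PP^4$ none of whose Artinian reductions has the weak Lefschetz property; these reductions have central simple modules in degrees that are too low. This answers a question in the problem list of Juhnke-Kubitzke and Mir\'o-Roig. The $h$-vector of such a curve can contain any prescribed pattern of rises and falls.
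\end{abstract}

\maketitle

\section{introduction}

Let $C\subset\PP^r$ be an arithmetically Cohen--Macaulay (ACM) curve. An {\em Artinian reduction} of $C$ is a quotient $A$ of its homogeneous coordinate ring by a regular sequence of two linear forms. The numbers $h_j=\dim A_j$ depend only on $C$ and form its {\em $h$-vector}. The algebra $A$ has the {\em weak Lefschetz property} (WLP) if, for some linear form $z$, every map $\times z:A_j\to A_{j+1}$ is injective or surjective. It has the {\em strong Lefschetz property} (SLP) if the same holds for all powers of some $z$. Either property forces the $h$-vector to be unimodal, and in characteristic zero both hold when $r\le 3$ (\cite{HMNW} Propositions 3.5 and 4.4). The next case is posed, and described as completely wide open, in Section 3 of \cite{JM}: does every irreducible ACM curve in $\PP^4$ have an Artinian reduction with the SLP?

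Two earlier results come close to this question. Ahn and Migliore \cite{AM} showed that the general hyperplane section of a smooth curve need not have the WLP, but the ACM case remained open. Stanley \cite{St} conjectured that the $h$-vector of a standard graded Cohen--Macaulay domain is log-concave, and Niesi and Robbiano \cite{NR} found the counterexample $(1,3,5,4,4,1)$, which is however unimodal.

Harima, Wachi and Watanabe \cite{HWW} proved the SLP for certain complete intersections by viewing them as extensions of smaller ones and reading off, from the two ends, the central simple modules of \cite{HW}. Extensions also appear in our examples. We produce curves for which every Artinian reduction is an extension
\[
0\to T\to A\to A''\to 0,
\]
where $T$ is dual to a quotient of a complete intersection chosen in advance. The central simple modules of $T$ then lie in degrees too low for $A$ to have the WLP. The curves are degeneracy loci of two sections of a Buchsbaum--Rim bundle. Such loci, and the computation of their cohomology by the Eagon--Northcott complex, go back to Migliore, Nagel and Peterson \cite{MNP}; we prove the part that we need.

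Section 2 describes how central simple modules behave in an extension. Theorem~\ref{th1} in Section 3 answers the question of \cite{JM} in the negative, even for smooth curves and the WLP. Theorem~\ref{th2} in Section 4 shows that the $h$-vector of a smooth ACM curve in $\PP^4$ can rise and fall in any prescribed way. Thus unimodality fails for normal Cohen--Macaulay domains of codimension three, the least possible codimension.

We work over an algebraically closed field $K$ of characteristic zero. We put $R=K[x_0,\ldots,x_4]$ and write $H^i_*(\cF)=\bigoplus_j H^i(\cF(j))$ for a sheaf $\cF$.

\section{Central simple modules}

The following notion is due to Harima and Watanabe \cite{HW}. We state it for modules, and we index the pieces by the size of the Jordan blocks.

\begin{definition}
Let $V$ be a graded $R$-module of finite length and let $z$ be a linear form. For $p\ge 1$ put
\[
U^{(p)}(V,z)=\bigl((0:_Vz^p)+zV\bigr)/\bigl((0:_Vz^{p-1})+zV\bigr).
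\]
The non-zero modules among these are the {\em central simple modules} of $(V,z)$.
\end{definition}

\begin{remark}\label{strings}
As a graded $K[z]$-module, $V$ is a direct sum of modules $(K[z]/(z^p))(-i)$. We call such a summand a {\em string}, and say that it {\em begins} in degree $i$ and {\em ends} in degree $i+p-1$. It occurs $\dim U^{(p)}(V,z)_i$ times. The numbers of strings beginning and ending in degree $j$ are, respectively,
\[
\sum_p\dim U^{(p)}(V,z)_j=\dim (V/zV)_j,\qquad
\sum_p\dim U^{(p)}(V,z)_{j-p+1}=\dim(0:_Vz)_j .
\]
In particular, $\dim V_{j}-\dim V_{j-1}$ is the number of strings beginning in degree $j$ minus the number ending in degree $j-1$.
\end{remark}

\begin{lemma}\label{extension}
Let $0\to T\to A\to A''\to 0$ be an exact sequence of graded $R$-modules of finite length, and let $z$ be a linear form.
\begin{itemize}
\item[(1)] At least as many strings of $A$ as of $T$ end in any given degree. If a string of $T$ ends in degree $j$ and a string of $A$ begins in degree $j+1$, then $\times z:A_j\to A_{j+1}$ is neither injective nor surjective.
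\item[(2)] Suppose that $\times z$ is injective on $A''_j$ for all $j\le m$. Then the natural map $U^{(p)}(T,z)_i\to U^{(p)}(A,z)_i$ is bijective whenever $i+p-1\le m$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) This follows from Remark~\ref{strings} and the inclusion $0:_Tz\subset 0:_Az$.

(2) Let $i+p-1\le m$. Then $\times z^p$ is injective on $A''_i$, so every element of $A_i$ killed by $z^p$ lies in $T$. This gives surjectivity. Suppose that $v\in(0:_Tz^p)_i$ can be written as $v'+zw$ with $v'\in (0:_Az^{p-1})_i$ and $w\in A_{i-1}$. Then $v'\in T$, and so $zw\in T$. Since $\times z$ is injective on $A''_{i-1}$, we get $w\in T$. This gives injectivity.
\end{proof}

\section{First theorem}

\begin{theorem}\label{th1}
Let $B=R/(f_0,\ldots,f_4)$ be any Artinian complete intersection defined by forms of degree $d\ge1$. Let $a\ge 9d-4$ and put $m=2a+2d-3$. Let $\psi$ be a $2\times5$ matrix of forms of degree $a$ whose rows are general syzygies of $(f_0,\ldots,f_4)$. Then the $2\times 2$ minors of $\psi$ define a smooth irreducible ACM curve $C\subset\PP^4$ with the following properties.
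\begin{itemize}
\item[(1)] Every Artinian reduction $A=R/(I_C,l_1,l_2)$ contains an ideal $T$ isomorphic to the graded dual of $\ol B=B/(l_1,l_2)B$, shifted so that $T_j\cong(\ol B_{m-j})^*$.
\item[(2)] For every such $A$ and every linear form $z$, the map $\times z:A_j\to A_{j+1}$ is neither injective nor surjective for $m-d<j\le m$. In particular, no Artinian reduction of $C$ has the WLP.
\item[(3)] Fix independent linear forms $l_1,l_2,z$. If $a$ is sufficiently large and $\psi$ is general, then $l_1,l_2$ define an Artinian reduction $A$, and
\[
U^{(p)}(A,z)_i\cong U^{(p)}(T,z)_i\quad\text{for } i+p-1\le m .
\]
\end{itemize}
\end{theorem}

We carry out the construction with a matrix in place of $(f_0,\ldots,f_4)$, since this is needed in Section 4. Let $\beta\ge1$, and let
\[
F=\bigoplus_{j=1}^{n+4}R(-\alpha_j),\qquad G=\bigoplus_{i=1}^{n}R(-\beta_i)
\qquad(0\le\alpha_j,\beta_i\le\beta).
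\]
Put
\[
b=\sum_i\beta_i-\sum_j\alpha_j,\qquad P(t)=\sum_jt^{\alpha_j}-\sum_it^{\beta_i},
\]
and assume that $b\ge0$. Let $\varphi:G\to F$ be a graded map which has rank $n$ at every point of $\PP^4$. It gives an exact sequence of vector bundles
\[
0\to\cG\to\cF\to\cQ\to0 .
\]
Here $\cQ$ has rank $4$, so that $\Lambda^4\cQ=\cO(b)$ and $\Lambda^3\cQ=\cQ^*(b)$. We also have the standard exact sequence
\begin{equation}\label{wedge}
0\to S^2\cG\to\cG\otimes\cF\to\Lambda^2\cF\to\Lambda^2\cQ\to0 .
\end{equation}
Denote by $\cJ$ the image of $\cG\otimes\cF$ in $\Lambda^2\cF$.

Fix an integer $a\ge b+3\beta$ and a general map $\psi:\cQ\to\cO(a)^2$. Let $C$ be the subscheme whose ideal sheaf $\cI_C$ is the image of $\Lambda^2\psi:\Lambda^2\cQ(-2a)\to\cO$. Put $I_C=H^0_*(\cI_C)$.

\begin{lemma}\label{curve}
The scheme $C$ is a smooth irreducible ACM curve, and the following hold.
\begin{itemize}
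\item[(1)] The map $\Lambda^2F(-2a)\to I_C$ is surjective in all degrees $j<2a+2\beta$.
\item[(2)] The polynomial $h(t)=\sum_jh_jt^j$ is given by
\[
(1-t)^3h(t)=1-t^{2a}\,\frac{P(t)^2-P(t^2)}{2}+2t^{3a-b}P(t^{-1})-3t^{4a-b}.
\]
The last two summands involve only degrees $\ge 2a+2\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
The bundle $\cQ^*(a)=\Lambda^3\cQ(a-b)$ is a quotient of $\Lambda^3\cF(a-b)$, so it is globally generated. Hence the evaluation map from $\PP^4\times\operatorname{Hom}(\cQ,\cO(a)^2)$ to the total space of $\cQ^*(a)^2$ is smooth and surjective. Among $2\times4$ matrices, the zero matrix has codimension $8$, and away from it the $2\times2$ minors define a smooth subscheme of codimension $3$. By generic smoothness, $C$ is either empty or smooth of pure dimension one.

Therefore the Eagon--Northcott complex of $\psi$ is exact (\cite{E} Theorem A2.10). We split it into
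\begin{gather}
0\to\cO(b-4a)^3\to\cQ^*(b-3a)^2\to\cK\to0,\label{en1}\\
0\to\cK\to\Lambda^2\cQ(-2a)\to\cI_C\to0.\label{en2}
\end{gather}

Line bundles on $\PP^4$ have no $H^1$, $H^2$ or $H^3$. So \eqref{wedge} gives $H^1_*(\cJ)=H^2_*(\cJ)=0$ and $H^1_*(\Lambda^2\cQ)=0$, and $M=H^0_*(\Lambda^2\cQ)$ has the resolution
\begin{equation}\label{resM}
0\to S^2G\to G\otimes F\to\Lambda^2F\to M\to0 .
\end{equation}
In the same way, $0\to\cQ^*\to\cF^*\to\cG^*\to0$ gives $H^2_*(\cQ^*)=0$ and
\begin{equation}\label{dual}
0\to H^0_*(\cQ^*)\to F^*\to G^*\to H^1_*(\cQ^*)\to0 .
\end{equation}
From \eqref{en1} we obtain $H^2_*(\cK)=0$ and
\begin{equation}\label{K}
H^0_*(\cK)=H^0_*(\cQ^*(b-3a))^2/R(b-4a)^3,\qquad H^1_*(\cK)=H^1_*(\cQ^*(b-3a))^2 .
\end{equation}
Now \eqref{en2} gives $H^1_*(\cI_C)=0$ and
\begin{equation}\label{ideal}
0\to H^0_*(\cK)\to M(-2a)\to I_C\to H^1_*(\cK)\to0 .
\end{equation}

Let $j<2a+2\beta$. Then $j+b-3a<-\beta$, so $F^*$ and $G^*$ vanish in degree $j+b-3a$. By \eqref{dual} and \eqref{K}, the outer terms of \eqref{ideal} vanish in degree $j$. Together with \eqref{resM} this proves (1). In particular $(I_C)_0=0$, so $C$ is not empty. Since $H^1_*(\cI_C)=0$, the curve $C$ is ACM and connected. Being smooth, it is irreducible.

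Finally we compare Hilbert series, each multiplied by $(1-t)^5$. By \eqref{resM}, $M$ contributes $(P(t)^2-P(t^2))/2$. By \eqref{dual} and \eqref{K}, $H^0_*(\cK)$ minus $H^1_*(\cK)$ contributes $2t^{3a-b}P(t^{-1})-3t^{4a-b}$. So \eqref{ideal} yields the formula in (2). The last assertion holds because $3a-b-\beta\ge 2a+2\beta$.
\end{proof}

Let $D$ be the cokernel of the map $G^*\otimes F^*\to S^2G^*$ dual to the first map of \eqref{resM}. It is the second symmetric power of the cokernel of $\varphi^*$, and so it has finite length.

\begin{lemma}\label{submodule}
Let $A=R/(I_C,l_1,l_2)$ be any Artinian reduction of $C$, and put $\ol D=D/(l_1,l_2)D$. Then $A$ contains an ideal $T$ isomorphic to the graded dual of $\ol D$, shifted so that $T_j\cong(\ol D_{2a-3-j})^*$.
\end{lemma}

\begin{proof}
Put $\ol R=R/(l_1,l_2)$ and write $A=\ol R/\ol I$. The plane $\Pi=\{l_1=l_2=0\}$ does not meet $C$. Hence \eqref{wedge}, \eqref{en1} and \eqref{en2} restrict to exact sequences of vector bundles on $\Pi$. Let $W=H^0_*(\Lambda^2\cQ(-2a)|_\Pi)$, let $W'\subset W$ be the image of $\Lambda^2F(-2a)\otimes\ol R$, and put $T=W/W'$.

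Line bundles on $\Pi$ have no $H^1$. So \eqref{wedge} gives
\[
T(2a)\cong H^1_*(\cJ|_\Pi)\cong
\ker\bigl(H^2_*(S^2\cG|_\Pi)\to H^2_*((\cG\otimes\cF)|_\Pi)\bigr).
\]
By Serre duality on $\Pi$, the module $T$ is the shifted dual of $\ol D$ described in the statement. Since $D$ vanishes in degrees below $-2\beta$, we have $T_j=0$ for $j>2a+2\beta-3$.

The map $\Lambda^2\psi$ induces a homomorphism $\mu:W\to\ol R$ with $\mu(W')\subset\ol I$, and hence a homomorphism $T\to A$. It remains to show that the latter is injective in each degree $j<2a+2\beta$. In such a degree $\mu(W'_j)=\ol I_j$ by Lemma~\ref{curve} (1), so it is enough to show that $\mu$ is injective on $W_j$. Its kernel is $H^0(\cK(j)|_\Pi)$, which by \eqref{en1} is a quotient of $H^0(\cQ^*(j+b-3a)|_\Pi)^2$. This space is zero, because $\cQ^*$ is a subbundle of $\cF^*$ and $j+b-3a<-\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
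Take $n=1$, $F=R^5$, $G=R(-d)$ and $\varphi=(f_0,\ldots,f_4)^{\mathrm t}$, with $b=\beta=d$. A map $\cQ\to\cO(a)^2$ is the same as a matrix $\psi$ whose rows are syzygies, and $a\ge 9d-4\ge 4d=b+3\beta$. So $C$ is a smooth irreducible ACM curve by Lemma~\ref{curve}.

(1) Here $D\cong B(2d)$, so this is Lemma~\ref{submodule}.

(2) The space $(0:_Tz)_j$ is dual to $(\ol B/z\ol B)_{m-j}$. In degrees below $d$, the ring $\ol B/z\ol B$ agrees with a polynomial ring in at least two variables. Thus a string of $T$ ends in each degree $j$ with $m-d<j\le m$.

We claim that $(A/zA)_{m+1}\ne0$. For this we may assume that $z\neq0$ in $\ol R$, so that $S=\ol R/(z)$ is a polynomial ring in two variables. Since $m+1<2a+2d$, Lemma~\ref{curve} (1) shows that the image of $I_C$ in $S_{m+1}$ is spanned by the products of the ten minors of $\psi$ with $S_{2d-2}$. Hence
\[
\dim(A/zA)_{m+1}\ge(2a+2d-1)-10(2d-1)=2a-18d+9>0 .
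\]
As $A/zA$ is standard graded, it is non-zero in every degree from $0$ to $m+1$. So a string of $A$ begins in each of these degrees, and Lemma~\ref{extension} (1) applies.

(3) Let $\Pi=\{l_1=l_2=0\}$ and $L=\Pi\cap\{z=0\}$. A general $\psi$ has rank two at every point of $\Pi$, since $\cQ^*(a)$ is globally generated and the rank drops in codimension $3$. So $l_1,l_2$ define an Artinian reduction.

We first show that, for large $a$ and general $\psi$, the map
\[
\mu_L:H^0(\Lambda^2\cQ(j-2a)|_L)\to H^0(\cO_L(j))
\]
induced by $\Lambda^2\psi$ is injective for all $j\le m+1$. This is an open condition on $\psi|_L$. For large $a$, every map $\cQ|_L\to\cO_L(a)^2$ extends to $\PP^4$ by Serre vanishing. So it suffices to find one suitable map on $L$. Write $\cQ|_L=\bigoplus_{i=1}^4\cO_L(q_i)$, where $q_i\ge0$ and $\sum q_i=d$. Let $s$ be an affine coordinate on $L$ and put $w=3d$. For $a\ge 22d$ the matrix
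\[
\begin{bmatrix}1&0&s^{w}&s^{3w}\\0&1&s^{2w}&s^{7w}\end{bmatrix}
\]
defines a map $\cQ|_L\to\cO_L(a)^2$. Its six minors have degrees $0,w,2w,3w,7w,8w$. An element of the source of $\mu_L$ consists of six polynomials in $s$ of degree at most $3d-2<w$, and $\mu_L$ adds up their products with the minors. The non-zero products have distinct degrees, so $\mu_L$ is injective.

We now use the notation of the proof of Lemma~\ref{submodule}. In degrees at most $m+1$, the algebra $A''=A/T$ agrees with $\ol R/\mu(W)$. Let $j\le m$, and suppose that $v\in\ol R_j$ satisfies $zv=\mu(\sigma)$ with $\sigma\in W_{j+1}$. Then $\mu_L(\sigma|_L)=0$, so $\sigma|_L=0$. Hence $\sigma=z\sigma'$ for some $\sigma'\in W_j$, and $v=\mu(\sigma')$. Thus $\times z$ is injective on $A''_j$, and Lemma~\ref{extension} (2) gives the assertion.
\end{proof}

\begin{remark}
Take $f_i=x_i$ and $a=5$. By Lemma~\ref{curve} (2), the curve has degree $434$ and $h$-vector
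\[
(1,3,6,10,15,21,28,36,45,55,56,53,45,30,18,9,3).
\]
This sequence is log-concave, so it does not reveal the failure of the WLP. The ideal $T$ is spanned by a socle element of degree $9$, whereas $h_9<h_{10}$.
\end{remark}

\section{Second theorem}

\begin{theorem}\label{th2}
Let $k$ be a positive integer.
\begin{itemize}
\item[(1)] Given signs $\varepsilon_1,\ldots,\varepsilon_k\in\{1,-1\}$, there are a smooth irreducible ACM curve in $\PP^4$ and an integer $c$ such that
\[
\varepsilon_i\,(h_{c+i}-h_{c+i-1})>0\quad\text{for } 1\le i\le k .
\]
\item[(2)] For every $r\ge4$ there is a smooth irreducible non-degenerate ACM curve in $\PP^r$ whose $h$-vector has at least $k$ peaks.
\end{itemize}
In particular, every irreducible ACM curve in $\PP^r$ has an Artinian reduction with the SLP if and only if $r\le3$.
\end{theorem}

\begin{remark}
Here is an explicit case. Let $\varphi:R(-1)^4\to R^8$ be the map $g_i\mapsto\sum_{s=0}^4x_se_{i+s}$, and let $a=12$. Then $P(t)=8-4t$, and Lemma~\ref{curve} (2) reads
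\[
(1-t)^3h(t)=1-28t^{24}+32t^{25}-10t^{26}-8t^{31}+16t^{32}-3t^{44}.
\]
So $C$ has degree $5404$, we have $h_j=\binom{j+2}{2}$ for $j\le23$, and $h_{23},h_{24},\ldots$ are
\[
\mathbf{300},\mathbf{297},\mathbf{299},296,288,275,257,234,198,165,135,108,84,63,45,30,18,9,3.
\]
The ideal $T$ of Lemma~\ref{submodule} is a $10$-dimensional space in degree $23$. It accounts for the first peak, since $A/T$ has a unimodal Hilbert function.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th2}]
(1) Put
\[
\Gamma=\{0\}\cup\{k+i\mid\varepsilon_i=-1\},\qquad q(t)=\sum_{\gamma\in\Gamma}t^\gamma .
\]
Let $u$ be a large integer. Let $\gamma_1\le\cdots\le\gamma_n$ list each element of $\Gamma$ exactly $u^2$ times, so that $n=u^2|\Gamma|$. We use the construction of Section 3 with
\[
\alpha_1=\cdots=\alpha_4=0,\quad \alpha_{i+4}=\gamma_i,\quad\beta_i=\gamma_i+1,\quad
\beta=2k+1,\quad a=u^3 .
\]
Then $b=n$, and $a\ge b+3\beta$ for large $u$. With $g_i$ and $e_j$ the bases of $G$ and $F$, define
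\[
\varphi(g_i)=\sum_{s=0}^4x_s^{\beta_i-\alpha_{i+s}}e_{i+s}.
\]
All the exponents are positive, because $\alpha_{i+s}\le\alpha_{i+4}<\beta_i$. At a given point of $\PP^4$, let $s$ be the least index with $x_s\ne0$. The rows of $\varphi$ belonging to $e_{1+s},\ldots,e_{n+s}$ form at this point a triangular matrix with non-zero diagonal. So $\varphi$ has rank $n$ everywhere, and Lemma~\ref{curve} gives a smooth irreducible ACM curve $C$. Put $c=2a+k$.

Case 1: Suppose that $\varepsilon_i=-1$. Choose an Artinian reduction $A$ and a non-zero $z\in A_1$. Since the entries of $\varphi$ have positive degree, the basis of $S^2G^*$ gives a minimal system of generators of $D$. There are $u^2$ basis elements of $G^*$ of degree $-1$ and $u^2$ of degree $-(k+i+1)$. Their products are $u^4$ minimal generators of $D$ of degree $-(k+i+2)$, and they remain independent in $\ol D/z\ol D$. By Lemma~\ref{submodule}, at least $u^4$ strings of $T$ end in degree $2a+k+i-1=c+i-1$. The same holds for $A$, by Lemma~\ref{extension} (1). On the other hand, $A/zA$ is a quotient of a polynomial ring in two variables, so at most $c+i+1$ strings begin in degree $c+i$. By Remark~\ref{strings}, for large $u$,
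\[
h_{c+i}-h_{c+i-1}\le 2u^3+2k+1-u^4<0 .
\]

Case 2: Suppose that $\varepsilon_i=1$. We have $P(t)=4+u^2(1-t)q(t)$. By Lemma~\ref{curve} (2), in degrees below $2a+2\beta$ the polynomial $(1-t)h(t)$ agrees with
\[
\frac1{(1-t)^2}-t^{2a}\left(\frac{6}{(1-t)^2}
+u^2\,\frac{8q(t)-(1+t)q(t^2)}{2(1-t)}+u^4\,\frac{q(t)^2}{2}\right).
\]
The degree $c+i$ lies in this range. Now $k+i\notin\Gamma$, and the sum of two non-zero elements of $\Gamma$ exceeds $2k$. So $t^{k+i}$ does not occur in $q(t)^2$. Since $q$ does not depend on $u$, we obtain
\[
h_{c+i}-h_{c+i-1}=2u^3+O(u^2),
\]
which is positive for large $u$.

(2) Apply (1) to a sequence of $2k$ runs of equal signs, each of length $r-3$, which are alternately positive and negative. Let $C\subset\PP^4$ be the resulting curve. It is non-degenerate by Lemma~\ref{curve} (1), so it settles the case $r=4$.

For $r\ge5$, let $X\subset\PP^r$ be the cone over $C$ with vertex $\PP^{r-5}$. It is ACM of dimension $r-3$ and smooth away from the vertex. The intersection $C'$ of $X$ with $r-4$ general quadrics misses the vertex, and by Bertini's theorem it is a smooth curve. It is ACM, hence irreducible, and its $h$-vector is given by $h'(t)=(1+t)^{r-4}h(t)$. In particular $h'_1=r-1$, so $C'$ is non-degenerate. Moreover,
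\[
h'_j-h'_{j-1}=\sum_{s=0}^{r-4}\binom{r-4}{s}(h_{j-s}-h_{j-s-1}).
\]
When $j$ is the last degree of a run, every term on the right has the sign of that run. Hence $h'$ has at least $k$ peaks.

For the final assertion, take $k=2$ when $r\ge4$, and recall that the SLP implies unimodality. When $r\le3$, an Artinian reduction is a graded quotient of $K[x,y]$, and every such algebra has the SLP by \cite{HMNW} Proposition 4.4.
\end{proof}

\end{document}
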